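# Vorticity growth for the 3D Euler equations without a velocity hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** The geometric criteria of Constantin–Fefferman–Majda, Deng–Hou–Yu and Hou–Shi assume both regularity of the vorticity direction and a pointwise bound on the velocity. We show that the second assumption can be dropped when the direction is Lipschitz in the high-vorticity region. For a finite-energy solution with a uniform Lipschitz constant, the vorticity grows at most double exponentially. For a nondecreasing Lipschitz constant $1/L(t)$, blow-up at time $T$ requires $\int_0^T L^{-5/2}dt=\infty$.

## 1. Introduction

Throughout, $u\not\equiv0$ solves the incompressible Euler equations on $\mathbb R^3\times[0,T)$ and belongs to $C([0,T);H^m)$ for every $m$. We write
$$\omega=\nabla\times u,\qquad \xi=\omega/|\omega|,\qquad \Omega(t)=\|\omega(t)\|_\infty .$$
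The norm $\|u(t)\|_2=\|u_0\|_2$ is conserved. By the Beale–Kato–Majda theorem [2], if $T<\infty$ and $\int_0^T\Omega\,dt<\infty$, then $u$ extends smoothly past $T$. Recent preprints construct blow-up from smooth data [1, 16], so it is natural to ask what geometry a singularity must have.

### 1.1 Known results

For Navier–Stokes, Constantin and Fefferman [5] showed that Lipschitz continuity of $\xi$ where $|\omega|$ is large prevents blow-up. The corresponding results for Euler need additional hypotheses.

- Constantin, Fefferman and Majda [6] assume $\int\|\nabla\xi\|_\infty^2dt<\infty$ and **bounded velocity** in a region of fixed size.
- Córdoba and Fefferman [8] exclude the uniform collapse of vortex tubes, assuming $\int\|u\|_\infty dt<\infty$.
- Deng, Hou and Yu [9] need regularity only along a shrinking vortex line segment, together with velocity bounds on it.
- Other criteria assume integrability of $|\omega|$ (see [3]) or regularity of the full vector $\omega$. In particular, Constantin [4] excludes blow-up if $\int\ell^{-5/2}dt<\infty$, where $\ell$ is a length formed from a Hölder seminorm of $\omega$. See also Constantin, Ignatova and Vicol [7, Theorem 2.1].

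Hou and Shi [11] sharpened [9] into a growth estimate. They consider vortex line segments of length $L(t)$, with curvature $\kappa$ and normal $n$, on which
$$\max|\omega|\ge c_0\Omega(t),\qquad \int\kappa\,ds\le C_0,\qquad\int|\nabla\cdot\xi|\,ds\le C_0. \tag{G}$$
Let $U_\xi$ and $U_n$ be the maxima of $|u\cdot\xi|$ and $|u\cdot n|$ on the segment. They also assume that the segments lie on one material line, that $|\omega|$ is largest at one endpoint, and that the other endpoint has tangential speed at most $C_lU_\xi$. Their proof takes $L$ nonincreasing. With $Q$ the mean of $|\omega|$ on the segment, their main theorem is
$$\Omega(t)\le \frac{e^{C_0}Q(0)}{c_0}\exp\int_0^t\frac{C_VU_\xi+C_UU_n}{L}\,dt'. \tag{1}$$
They deduce double exponential growth when $L\ge L_0>0$, under the further hypothesis $|u|\le C\log\Omega$ on the segment.

That hypothesis does not follow from the geometry. In a thin straight tube of bounded local energy, the velocity can be of order $\Omega^{1/2}$, up to logarithms. Inserting the general bound $\|u\|_\infty\lesssim\Omega^{3/5}$ into (1) does not exclude blow-up, even when $\xi$ is uniformly Lipschitz.

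### 1.2 New results

Call a ball $B(x,L)$ **$U$-coherent** at time $t$ if
$$L^{-3}\int_{B(x,L)}|u|^2\le U^2$$
and
$$|\xi(y)-\xi(y')|\le |y-y'|/L\quad\text{for all }y,y'\in B(x,L)\text{ at which }|\omega|\ge U/L .$$
The first condition always holds with $U=\|u_0\|_2L^{-3/2}$.

**Theorem 1.** Let $L(t)>0$ be nonincreasing, let $U(t)>0$ be nondecreasing, and put $f=U/L$. Assume one of the following.

- **(H)** For every $t$ and every $x$ with $|\omega(x,t)|\ge\Omega(t)/2$, the ball $B(x,L(t))$ is $U(t)$-coherent. In this case put $c_0=1$.
- **(H′)** There are $c_0\in(0,1]$ and one fluid particle $p(t)$ such that, for every $t$, $|\omega(p(t),t)|\ge c_0\Omega(t)$ and $B(p(t),L(t))$ is $U(t)$-coherent.

Then, with an absolute constant $C$,
$$\Omega(t)\le 2f(t)\,R_0^{\ \exp\left(C\int_0^tf\right)},\qquad R_0=c_0^{-1}\max\{48,\ \Omega(0)/f(0)\}. \tag{2}$$
In particular, there is no blow-up at $T$ if $\int_0^TU/L\,dt<\infty$.

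Thus the pointwise velocities in (1) are replaced by a root-mean-square velocity, which the energy controls.

**Corollary 2.**

(a) Let $L>0$ be nonincreasing, and suppose that $\xi(\cdot,t)$ is $1/L(t)$-Lipschitz on $\{|\omega|\ge\|u_0\|_2L(t)^{-5/2}\}$. Then (2) holds with $f=\|u_0\|_2L^{-5/2}$ and $c_0=1$. There is no blow-up at $T$ if $\int_0^TL^{-5/2}dt<\infty$.

(b) Suppose that, for some $\Omega_0$, the field $\xi$ is Lipschitz on $\{|\omega|\ge\Omega_0\}$, uniformly in $t<T$. Then there is no blow-up at $T$, and $\Omega(t)\le\exp(C'e^{C't})$. The constant $C'$ depends only on $\|u_0\|_2$, $\Omega(0)$, $\Omega_0$ and the Lipschitz constant.

Part (a) is Theorem 1 with $U=\|u_0\|_2L^{-3/2}$. Part (b) is (a) with $L$ a small constant. To my knowledge, even the absence of blow-up in (b) is new.

Every smooth solution satisfies the Lipschitz hypothesis of (a) for some $L$. Indeed, if $\|\nabla\omega\|_\infty\le G(t)$ with $G$ nondecreasing, one may take $L=(\|u_0\|_2/2G)^{2/7}$. Taking $G=C(T-t)^{-1-\gamma}$ recovers the necessary condition $\gamma\ge2/5$ for blow-up from [7]. Part (a) itself needs no regularity of $|\omega|$.

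Theorem 1 follows from a local statement.

**Theorem 3.** There is an absolute constant $c>0$ with the following property. Suppose that, throughout a compact time interval $J$, the ball $B(x_0,L)$ is $U$-coherent and $|\omega|\le\Omega_*$ on it, and that
$$|J|\le \frac{cL}{U\log(e+\Omega_*L/U)} .$$
Let $p$ be a particle with $p(t_0)=x_0$ and $|\omega(x_0,t_0)|\ge3U/L$ for some $t_0\in J$. Then, for all $t\in J$,
$$|p(t)-x_0|\le L/100,\qquad|\omega(p(t),t)-\omega(x_0,t_0)|\le|\omega(x_0,t_0)|/100 .$$

**Scope.** Like [6], and unlike [9, 11], these results use regularity of $\xi$ across vortex lines. Unlike in [5], orientation matters: strong antiparallel tubes at distance $d$ force $L\lesssim d$. I do not claim that the double exponential is sharp.

When only (G) is available, we improve (1) in two other ways.

**Theorem 4.**

(a) Suppose that at each time some segment of length $L(t)\le L_*$ satisfies (G), with $L$ measurable. No relation between the segments at different times is assumed, and there are no endpoint or monotonicity conditions. Then, for $0<\beta\le1$,
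$$\Omega(t)\le C\,\Omega(0)\Big(\frac{L_*}{L(t)}\Big)^{\beta}\exp\Big(C\int_0^t\frac{\|u\|_\infty}{L}\,dt'\Big),\qquad C=C(\beta,c_0,C_0).$$
In particular, there is no blow-up at $T$ if $\int_0^T(1+\|u\|_\infty)L^{-1}dt<\infty$.

(b) Under the hypotheses of Hou and Shi listed above, (1) holds with $C_U=C_0$ and $C_V=2+(e^{C_0}-1)(C_l+1)$.

The constants in [11] are $C_U=C_0(2e^{C_0}-1)$ and $C_V=2(C_0+1)e^{C_0}+(e^{C_0}-1)(C_l+1)$.

### 1.3 Method and notation

Particles in a coherent region may move very fast, but we show that they cannot travel far. On a cross-section, the vortex lines move like a positive measure under an antisymmetric kernel, and this confines each line (Section 2). Motion along a line is then controlled by a sum over scales (Section 3). Two confined particles on one line bound its stretching.

Several ingredients have precedents. Symmetrizing the kernel is classical in planar confinement [12, 15]. Hölder bounds for finitely many point vortices, with constants depending on their number, appear in [10]. The logarithmic flux bound in (8) is familiar from vortex sheets of one sign [14], and local fluxes are used for Navier–Stokes in [13]. The cancellation in $u\cdot\xi$ is noted in [9]. The summation over nested partitions follows Young [17].

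We write $B_r=B(0,r)$ and $\operatorname{osc}_Ig=\sup_{t,t'\in I}|g(t)-g(t')|$. Let $\Phi^t_\sigma$ denote the flow of the vector field $\omega(\cdot,t)$. We use two standard facts.

- **Cauchy's formula:** if $p(t)$ is a particle, then so is $\Phi_\sigma^t(p(t))$ for each fixed $\sigma$.
- Since $\nabla\cdot\omega=0$, we have $\xi\cdot\nabla\log|\omega|=-\nabla\cdot\xi$.

## 2. Confinement for antisymmetric interactions

**Lemma 5.** Let $C_1\ge1$, $R\ge10$, $E\ge0$, $0<\delta\le1/100$ and $\Lambda=\log(1/\delta)$. Let $\mu$ be a finite positive measure on a set of labels. The set contains a distinguished label $0$, which may have zero mass.

For $t$ in a compact interval $I$, let $W_a(t)\in\mathbb R^4$, with $W$ and $\dot W$ bounded, measurable in $a$ and continuous in $t$. Suppose that $|W_a-W_b|\le C_1R$ and
$$\Big|\dot W_a-\int K(a,b,t)\,d\mu(b)\Big|\le E\quad\text{whenever }|W_a-W_0|\le R,$$
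where
$$K(a,b,t)=-K(b,a,t),\qquad |K(a,b,t)|\le \frac{C_1}{|W_a-W_b|+\delta}.$$
Put
$$A(t)=\int\min\{|W_b-W_0|,\ |W_b-W_0|^{-1}\}\,d\mu(b).$$
There is $\varepsilon_1=\varepsilon_1(C_1)>0$ such that $\int_I(\Lambda A+E)\,dt\le\varepsilon_1$ implies $\operatorname{osc}_IW_0\le1$.

*Proof.* Constants depend only on $C_1$. The case $\mu=0$ is trivial. Suppose the conclusion fails. After translating and shrinking $I$ to $[t_1,t_2]$, we have $W_0(t_1)=0$, $|W_0|\le1$ on $I$, and $W_0(t_2)=e$ for a unit vector $e$. Put $X=e\cdot W_0$.

If $\psi$ is smooth and constant outside $B_{R/2}$, antisymmetry gives
$$\Big|\frac d{dt}\int\psi(W_a)d\mu\Big|\le C\iint\frac{|\nabla\psi(W_a)-\nabla\psi(W_b)|}{|W_a-W_b|+\delta}\,d\mu\,d\mu+E\int|\nabla\psi(W_a)|\,d\mu. \tag{3}$$

**Step 1: part of the crossing is fast.** Let $m(x)=(1+|x|)^{-1}$. Choose a smooth $\phi$ that equals $1$ on $B_2$, is constant outside $B_{R/2}$, is comparable to $m$ for $|x|\le C_1R+1$, and satisfies $|\nabla^k\phi|\le Cm^{k+1}$ for $k=1,2$. Choose $g\in C_c^\infty(B_3)$ equal to $e\cdot x$ on $B_2$.

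For $\psi\in\{\phi,g\}$ we have
$$|\nabla\psi(x)-\nabla\psi(y)|\le C|x-y|\,m(x)m(y).$$
To check this, assume $|x|\le|y|$. Use the second derivative bound if $|x-y|\le(1+|y|)/2$, and the first derivative bound otherwise. The left side vanishes when $x,y\in B_2$. Moreover, $\int_{|W_b|\ge2}m(W_b)d\mu\le CA$.

Hence $M=\int\phi(W_a)d\mu$ and $P=\int g(W_a)d\mu$ satisfy
$$|\dot M|+|\dot P|\le CM(A+E),\qquad |P-XM|\le CA .$$
The first bound is (3). The second follows by treating $|W_a|<2$ and $|W_a|\ge2$ separately.

Let $M_1,P_1$ be the values at $t_1$. Gronwall's inequality gives $|M-M_1|+|P-P_1|\le C\varepsilon_1M_1$. For small $\varepsilon_1$ it follows that $M\le2M_1$ and
$$|X-P_1/M_1|\le C\varepsilon_1+CA/M_1 .$$

One of the intervals $[0,\frac14]$ and $[\frac34,1]$ is at distance at least $\frac14$ from $P_1/M_1$. Call it $[X_1,X_1+\frac14]$. Choose $I'=[s_1,s_2]\subset I$ during which $X$ stays in this interval and moves from its left end to its right end. For small $\varepsilon_1$ we have $A\ge M_1/C$ on $I'$.

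Fix $v=CM_1$ so large that $\mu\{|W_a|\le4\}\le v/100$ on $I$. Then
$$(v\Lambda+E)|I'|\le C\varepsilon_1. \tag{4}$$

**Step 2: a moving barrier.** Choose a smooth function $\pi$ equal to $e\cdot x$ on $B_2$ and to $-3$ outside $B_3$. Write $\pi_a=\pi(W_a)$, so that $\pi_0=X$. Let $\Theta$ be smooth and convex, with $\Theta(s)=\max(s,0)$ for $|s|\ge\delta$.

Let $V=C_2(v\Lambda+E)$, where $C_2$ is chosen below independently of $\varepsilon_1$. By (4), we may assume $V|I'|\le1/16$. For $t\in I'$ and $z\in[-1,2]$, define
$$z_*(t)=X_1+\tfrac18+V(t-s_1),\qquad F(z,t)=\frac v2(z-z_*(t))^2-\int\Theta(\pi_a-z)\,d\mu(a).$$
Then $F_{zz}\le v$ and $0\le F_z-v(z-z_*)\le v/100$. So $F$ is strictly decreasing for $z\le z_*-1/100$ and strictly increasing for $z\ge z_*$. Consequently
$$\mathcal G(t)=\min_{\delta\le l\le1}F(X(t)-l,t)-\min_{\delta\le l\le1}F(X(t)+l,t)$$
satisfies $\mathcal G(s_1)>0>\mathcal G(s_2)$.

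From now on we work at the last zero of $\mathcal G$. We will show that its right derivative there is positive, which is a contradiction.

The right derivative of a minimum over a compact $C^1$ family equals the derivative at some minimizer (Danskin's theorem). Thus there are minimizing points $\alpha\le X-\delta$ and $\beta\ge X+\delta$ such that $F(\alpha)=F(\beta)$ and
$$\mathcal G'_+=vV(\beta-\alpha)-\frac d{dt}\int\psi(W_a)d\mu+\dot X\,\big(F_z(\alpha)-F_z(\beta)\big). \tag{5}$$
Here $\psi=\Theta(\pi-\alpha)-\Theta(\pi-\beta)$, with $\alpha$ and $\beta$ held fixed. By the monotonicity of $F$, both points are within $0.3$ of $X$.

**Step 3: the minimizers have low density.** Let $y\in\{\alpha,\beta\}$ and $\delta\le r\le1/10$. Choose $r'\in[3r,5r]$ such that neither of $y\pm r'$ lies in $(X-\delta,X+\delta)$. Since the two minima are equal, $F(y\pm r')\ge F(y)$. Adding these two inequalities gives
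$$\int\big[\Theta(\pi_a-y+r')+\Theta(\pi_a-y-r')-2\Theta(\pi_a-y)\big]d\mu\le vr'^2 .$$
The bracket is nonnegative. It is at least $r'-r\ge2r$ when $|\pi_a-y|\le r$, because $\Theta(s)\le(s+r)/2$ for $|s|\le r$. Therefore
$$\mu\{|W_a|\le4,\ |\pi_a-y|\le r\}\le Cvr\quad(r\ge\delta),\qquad \int_{|W_b|\le4}\frac{d\mu(b)}{|\pi_b-y|+\delta}\le Cv\Lambda. \tag{6}$$
For $r>1/10$ the first bound follows from the choice of $v$. The second bound follows by dyadic summation.

**Step 4: the error terms in (5).** We have $\nabla\psi=\chi(\pi)\nabla\pi$, where $\chi(s)=\Theta'(s-\alpha)-\Theta'(s-\beta)\in[0,1]$. The function $\chi$ is supported in $[\alpha-\delta,\beta+\delta]$ and varies only within distance $\delta$ of $\alpha$ or $\beta$. By (6), the set $Z=\{a:\chi(\pi_a)\ne0\}$ has mass at most $Cv(\beta-\alpha)$. Also $|W_a|\le3$ on $Z$.

The integrand of the double integral in (3) vanishes unless one label lies in $Z$. For $a\in Z$ we bound it in three cases.

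- If $|W_b|>4$, it is at most $Cm(W_b)$.
- If $|W_b|\le4$ and $\chi(\pi_b)=\chi(\pi_a)$, it is at most $C$.
- Otherwise, some point between $\pi_a$ and $\pi_b$ is within $\delta$ of some $y\in\{\alpha,\beta\}$. The integrand is then at most $C/(|\pi_b-y|+\delta)$.

By (6), we obtain
$$\Big|\frac d{dt}\int\psi(W_a)d\mu\Big|\le Cv(\beta-\alpha)(v\Lambda+E).$$

For the last term of (5), let $y\in\{\alpha,\beta\}$. Then $F_z(y)=0$ unless $|y-X|=\delta$. In that case $|\pi_b-y|\le C|W_b-W_0|+\delta$, so (6) and $\int m(W_b)d\mu\le Cv$ give $|\dot X|\le C(v\Lambda+E)$. Taking $r=\delta$ in Step 3, we also have
$$0\le F(y\pm r')-F(y)\le\pm r'F_z(y)+vr'^2/2 .$$
Hence $|F_z(y)|\le3v\delta\le2v(\beta-\alpha)$.

Altogether, $\mathcal G'_+\ge v(\beta-\alpha)\big(V-C(v\Lambda+E)\big)$. This is positive once $C_2>C$. ∎

## 3. The estimate at one scale

Fix $\theta>0$. A **strong path** is a particle trajectory, restricted to a compact time interval, along which $|\omega|\ge2\theta$. A path $p$ is **$(\rho,\gamma)$-steady** if, for all $t,t'$ in its interval,
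$$|p(t)-p(t')|\le\rho,\qquad|\omega(p(t),t)-\omega(p(t'),t')|\le\gamma\,|\omega(p(t'),t')| .$$
Put $\eta=10^{-7}$.

**Proposition 6.** There is an absolute constant $c_*>0$ with the following property. Let $0<\theta\le1$, $\Omega_*\ge100$ and $\Lambda=\log\Omega_*$. Let $I$ be a compact interval with $|I|\le c_*/\Lambda$. Assume:

1. For $t\in I$, we have $\int_{B_{100}}|u|^2\le1$, and $|\omega|\le\Omega_*$ on $B_{100}$.
2. For $t\in I$, the field $\xi$ is $\eta$-Lipschitz on $\mathcal H_t=B_{100}\cap\{|\omega|\ge\theta\}$.
3. Every strong path on a subinterval of $I$ that meets $B_{10}$ is $(1,10^{-3})$-steady.

Then every strong path on $I$ that passes through the origin is $(10^{-1},10^{-4})$-steady.

The proof occupies this section. All constants are absolute. Put
$$\delta=1/\Omega_*,\qquad D=\Lambda^{1/2},\qquad N=\lceil\log_2\Omega_*\rceil .$$

### 3.1 Vortex lines and their flux

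Let $p_0$ be the given path, with $p_0(t_0)=0$. Rotate so that $\xi(0,t_0)=e_3$, and write $x=(x_h,z)$. By assumptions 2 and 3, $|\xi-e_3|\le0.01$ on $\mathcal H_t$ for all $t\in I$. Hence $q=\omega_h/\omega_3$ is $2\eta$-Lipschitz on $\mathcal H_t$, with $|q|\le0.02$. Also $\omega_3\ge-1$ on $B_{100}$.

By assumption 3 and continuity, a particle that is at some time in $B_{10}$ with $|\omega|\ge3\theta$ is a strong path on all of $I$. Define
$$S=\{a\in\mathbb R^2:\ |a|<9,\ |\omega(a,0,t_0)|>3\theta\},\qquad d\mu=1_S(a)\,\omega_3(a,0,t_0)\,da .$$
Our labels are the points of $S\cup\{0\}$.

The particle located at $(a,0)$ at time $t_0$ stays in $B_{10}$, with $|\omega|\ge2\theta$. Along its vortex line, $|\partial_s\log|\omega||\le3\eta$ as long as the line stays in the interior of $\mathcal H_t$. The line therefore continues inside $\mathcal H_t$ as a graph
$$\gamma_a(z,t)=(Y_a(z,t),z),\qquad|z|\le20,\quad|Y_a|\le11,$$
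on which $|\omega|$ varies by a factor of at most $1.001$.

Vortex lines move with the fluid. So, with $w=u_h-qu_3$,
$$\partial_zY_a=q(\gamma_a,t)=:q_a,\qquad \partial_tY_a=w(\gamma_a,t).$$
By uniqueness for these ODEs, different graphs are disjoint. Put $\varrho_{ab}(t)=|Y_a(0,t)-Y_b(0,t)|$. Gronwall's inequality in $z$ gives
$$\tfrac12\varrho_{ab}\le|Y_a-Y_b|\le2\varrho_{ab},\qquad|q_a-q_b|\le\varrho_{ab},\qquad|\partial_zq_a|\le1. \tag{7}$$

The identity $\nabla\cdot\omega=0$ and the third component of the vorticity equation read
$$\partial_z\omega_3+\nabla_h\cdot(\omega_3q)=0,\qquad\partial_t\omega_3+\nabla_h\cdot(\omega_3w)=0 .$$
Thus $\omega_3(\gamma_a,t)\det\nabla_aY_a$ is independent of $z$ and $t$. On the tube $\mathcal T_t=\{\gamma_a(z,t):a\in S,\ |z|<20\}$ we therefore have
$$\omega\,dx=(q_a,1)\,d\mu(a)\,dz .$$

Moreover, $|\omega|\le4$ on $B_5\setminus\mathcal T_t$. Indeed, consider a particle in $B_5$ with $|\omega|>4\theta$ at time $t$. At time $t_0$ it lies in $B_6$, with $|\omega|>3.9\theta$. Its vortex line then meets $\{z=0\}$ at a point of $S$, and the particle remains on that graph throughout $I$.

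**Lemma 7.** For every label $a$, every $t\in I$ and every $r>0$,
$$\mu\{b:\varrho_{ab}\le r\}\le C\min\big\{\Omega_*r^2,\ (\log(e+1/r))^{-1/2}\big\}. \tag{8}$$
Consequently,
$$\mu(S)\le C,\qquad\int_{\varrho_{ab}<\delta}\frac{d\mu(b)}{\varrho_{ab}}\le C,\qquad\int\log\Big(e+\frac1{\varrho_{ab}}\Big)d\mu(b)\le CD. \tag{9}$$

*Proof.* The first bound in (8) follows from $\omega_3\le\Omega_*$ on the plane $z=0$.

For the second, we may assume $r\le22$, since $\varrho_{ab}\le22$. Take the Lipschitz function
$$\varphi(x)=(1-|z|)_+\min\Big\{1,\ \frac{\log_+(60/|x_h-Y_a(z)|)}{\log(30/r)}\Big\}.$$
It is supported in $B_{100}$, and direct computation gives $\|\nabla\varphi\|_2+\|\varphi\|_1\le C(\log(30/r))^{-1/2}$. By (7), it equals $(1-|z|)_+$ on every line with $\varrho_{ab}\le r$. Since $\omega_3\ge-1$,
$$\mu\{b:\varrho_{ab}\le r\}-\|\varphi\|_1\le\int\omega_3\varphi\le\|u\|_{L^2(B_{100})}\|\nabla\varphi\|_2 .$$
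This proves (8).

Dyadic summation gives (9). In particular, the last integral is at most $C\sum_{0\le k\le N}(1+k)^{-1/2}+C\Omega_*\sum_{k>N}4^{-k}\le CD$. ∎

### 3.2 The velocity

**Lemma 8.** There is a kernel $K(a,b,z,t)$, antisymmetric in $a,b$, with $|K|+|\partial_zK|\le C/(\varrho_{ab}+\delta)$, such that at every point $x=\gamma_a(z,t)\in B_4$,
$$\Big|\partial_tY_a-\int K\,d\mu(b)\Big|\le CD,\qquad|u\cdot\xi|\le CD,\qquad|u|\le C\int_{\varrho_{ab}\ge\delta}\frac{d\mu(b)}{\varrho_{ab}}+CD. \tag{10}$$

*Proof.* Take $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Convolving $-\Delta u=\nabla\times\omega$ with $\chi(x)/(4\pi|x|)$ gives
$$u(x)=\frac1{4\pi}\int\chi(x-x')\frac{\omega(x')\times(x-x')}{|x-x'|^3}dx'+O(1).$$
The remainder is a convolution of $u$ with a smooth kernel supported in $B_1$, so assumption 1 bounds it. The part of the integral outside $\mathcal T_t$ is also $O(1)$. The remaining part is the integral against $d\mu(b)$ of
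$$\frac1{4\pi}\int_{-1}^1\chi(x-\gamma_b(z+s))\,\frac{\partial_z\gamma_b(z+s)\times(x-\gamma_b(z+s))}{|x-\gamma_b(z+s)|^3}\,ds .$$

Put $y=Y_a(z)-Y_b(z)$. The distance from $x$ to $\gamma_b(z+s)$ is comparable to $|y|+|s|$. The same holds for the point $\gamma_b(z)+s\,\partial_z\gamma_b(z)$ of the tangent line, and for all points between these two.

Removing $\chi$ therefore costs $O(1)$. Replacing $\gamma_b$ by its tangent line costs at most
$$C\int_{-1}^1\Big(\frac{|s|}{(|y|+|s|)^2}+\frac{s^2}{(|y|+|s|)^3}\Big)ds\le C\log(e+1/|y|).$$
Extending the integral to $s\in\mathbb R$ costs $O(1)$. The result is the straight-line kernel $k(q_b,y)$, where
$$k(q,y)=\frac1{2\pi}\frac{\mathbf t(q)\times(y,0)}{|\mathbf t(q)\times(y,0)|^2},\qquad \mathbf t(q)=\frac{(q,1)}{|(q,1)|}.$$
By (9),
$$u(x)=\int_{\varrho_{ab}\ge\delta}k(q_b,y)\,d\mu(b)+O(D).$$
This proves the third bound in (10).

The kernel $k$ is smooth for $y\neq0$, and it is odd and homogeneous of degree $-1$ in $y$. By (7), replacing $q_b$ by $q_a$ or by $\bar q=(q_a+q_b)/2$ changes it by $O(1)$. Since $k(q_a,y)\perp\mathbf t(q_a)=\xi(x)$, the second bound follows.

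The first bound follows from $\partial_tY_a=u_h-q_au_3$, with
$$K=1_{\{\varrho_{ab}\ge\delta\}}\big(k_h(\bar q,y)-\bar q\,k_3(\bar q,y)\big).$$
The indicator does not depend on $z$. The bound on $\partial_zK$ follows from $|\partial_z\bar q|\le1$ and $|\partial_zy|\le\varrho_{ab}$. ∎

### 3.3 Motion of the line through $p_0$

For $0<d\le1$, put
$$A_d(t)=\sqrt d+\int\min\Big\{\frac{\varrho_{0b}}d,\ \frac d{\varrho_{0b}}\Big\}d\mu(b).$$
Then $A_d\le C$, and
$$(d/d')A_d\le A_{d'}\le(d'/d)A_d\qquad(d\le d'). \tag{11}$$
For $k\ge1$ we also have
$$\sum_{i\ge k}A_{2^{-i}}\le C2^{-k/2}+C\int\min\{1,2^{-k}/\varrho_{0b}\}\,d\mu\le Ck^{-1/2}. \tag{12}$$
The last step splits the integral at $\varrho_{0b}=2^{-k/2}$ and uses (8).

Let $\varepsilon\in(0,1)$ be a small absolute constant. Call an interval $J\subset I$ **$d$-short** if
$$\Lambda\int_JA_d\,dt\le\varepsilon d^2 .$$
Such an interval satisfies $\Lambda|J|\le\varepsilon d^{3/2}$. By (11), it is $d'$-short for all $d'\in[d,1]$.

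**Lemma 9.** If $\varepsilon$ is small enough, then for $d\le10^{-2}$, every $d$-short interval $J$ and every $|z|\le3/2$,
$$\operatorname{osc}_JY_0(z,\cdot)\le d,\qquad\operatorname{osc}_Jq_0(z,\cdot)\le C\big(d+\sqrt{D|J|/\varepsilon}\big).$$

*Proof.* By (7), if $|Y_a(z)-Y_0(z)|\le1/2$, then $\gamma_a(z')\in B_4$ for all $|z'|\le2$. So (10) holds at those points.

For the first bound, apply Lemma 5 to $W_a=Y_a(z)/d\in\mathbb R^2\subset\mathbb R^4$, in the time variable $t/d^2$. Take $R=1/(2d)$, kernel $dK$ and $E=CDd$. The hypotheses hold with an absolute $C_1$. The quantity that must be small is at most
$$Cd^{-2}\int_J(\Lambda A_d+Dd)\,dt\le C\varepsilon .$$

For the second bound, let $h=d+\sqrt{D|J|/\varepsilon}\le d+d^{3/4}\le1/20$. Apply Lemma 5 to
$$W_a=\frac1h\Big(Y_a(z),\ \frac{Y_a(z+h)-Y_a(z)}h\Big),$$
in the time variable $t/h^2$, with $R=1/(2h)$. By (7), $|W_a-W_b|$ is comparable to $\varrho_{ab}/h$. The kernel is $\big(hK(z),\ K(z+h)-K(z)\big)$, which is admissible by Lemma 8, and $E=CD$. The quantity that must be small is at most
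$$Ch^{-2}\int_J(\Lambda A_h+D)\,dt\le C\varepsilon .$$
So the difference quotient of $Y_0$ oscillates by at most $h$ on $J$. By (7), it differs from $q_0(z)$ by at most $h$. ∎

### 3.4 Motion along the line

The bound on $u\cdot\xi$ does not by itself control the height of a particle, because $\xi$ may oscillate rapidly in time. The next lemma supplies that control.

**Lemma 10.** There are absolute constants $\varepsilon>0$ and $d_0=2^{-j_0}\le\eta$ with the following property. Let $j\ge j_0$, and let $J$ be $2^{-j}$-short. If $p(t)=\gamma_0(\zeta(t),t)$ is a particle with $|\zeta|\le3/2$ on $J$, then $\operatorname{osc}_J\zeta\le2^{-j}$.

*Proof.* Put $d=2^{-j}$. If $j\ge N$, then $d\le\delta$, and (10) gives $|\dot p|\le C\Lambda A_d/d$. Fix $\varepsilon$ so small that Lemma 9 holds and this estimate implies
$$\int_J|\dot p|\,dt\le d\qquad(j\ge N). \tag{13}$$
From now on, constants may depend on $\varepsilon$ but not on $d_0$.

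We argue by downward induction. Let $j_0\le j<N$, and assume the claim for all larger indices. Write $J=[s,s']$, $\tau=|J|>0$ and $\xi(t)=\xi(p(t),t)$. Subintervals of $J$ are also $d$-short, so it suffices to prove $|\zeta(s')-\zeta(s)|\le d$.

**Partitions.** For $j\le i\le N$, define
$$a_i=\frac1\tau\int_JA_{2^{-i}}dt,\qquad\nu_i=2^{i-j}+\varepsilon^{-1}4^i\Lambda\tau a_i .$$
Then $1\le\nu_j\le2$, and (11) gives $2\nu_i\le\nu_{i+1}\le8\nu_i$.

Let $\mathcal P_j=\{J\}$. For $i>j$, let $\mathcal P_i$ be the common refinement of three partitions of $J$:

- the partition $\mathcal P_{i-1}$;
- the partition into $\lceil\nu_i\rceil$ intervals of equal length;
- the partition into $\lceil\nu_i\rceil$ intervals with equal integrals of $A_{2^{-i}}$.

Then $\mathcal P_i$ has at most $C\nu_i$ members. Each is $2^{-i}$-short and has length at most $2\tau/\nu_i$.

On each member of $\mathcal P_i$ we have $\operatorname{osc}\zeta\le C2^{-i}$. For $i>j$ this is the induction hypothesis. For $i=j$ it holds because $\mathcal P_{j+1}$ has boundedly many members. Lemma 9 and (7) now give, on each member of $\mathcal P_i$,
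$$\operatorname{osc}p\le C2^{-i},\qquad\operatorname{osc}\xi\le C\big(2^{-i}+\sqrt{D\tau/\nu_i}\big). \tag{14}$$

**Riemann sums.** Put
$$\Sigma_i=\sum_{[t,t']\in\mathcal P_i}\xi(t)\cdot\big(p(t')-p(t)\big),\qquad e_i=4^{-i}\nu_i+\sqrt{D\tau\,4^{-i}\nu_i}.$$
Compare each member of $\mathcal P_i$ with the member of $\mathcal P_{i-1}$ containing it. By (14), $|\Sigma_i-\Sigma_{i-1}|\le Ce_i$. By (13) and (14), $|\Sigma_N-\int_J\xi\cdot\dot p\,dt|\le Ce_N$. Finally, $|\xi\cdot\dot p|\le CD$ by (10). Hence
$$|\xi(s)\cdot(p(s')-p(s))|=|\Sigma_j|\le CD\tau+C\sum_{i=j}^Ne_i .$$

**Summation.** By (12), $\sum_i a_i\le C$. By (12) and the Cauchy–Schwarz inequality, the terms with $k\le i<2k$ contribute at most $Ck^{1/4}$ to $\sum_i\sqrt{a_i}$. Summing over dyadic $k$ gives $\sum_{i\le N}\sqrt{a_i}\le CN^{1/4}\le C\Lambda^{1/4}$.

Since $4^{-i}\nu_i=2^{-i-j}+\varepsilon^{-1}\Lambda\tau a_i$, we obtain
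$$\sum_{i=j}^N e_i\le C\big(d^2+d\sqrt{D\tau}+\Lambda\tau+\tau\sqrt{D\Lambda}\,\Lambda^{1/4}\big)\le C(d^2+\Lambda\tau)\le Cd^{3/2}.$$
Here we used $\sqrt{D\Lambda}\,\Lambda^{1/4}=\Lambda$ and $\Lambda\tau\le d^{3/2}$.

Let $\Delta=|\zeta(s')-\zeta(s)|$. By Lemma 9, the horizontal displacement of $p$ is at most $d+0.02\Delta$. Since $|\xi-e_3|\le0.01$,
$$0.99\,\Delta\le0.01\,(d+0.02\,\Delta)+Cd^{3/2}.$$
For $d\le d_0$, with $d_0$ a small absolute constant, this gives $\Delta\le d$. ∎

### 3.5 Proof of Proposition 6

Since $A_{d_0}\le C$, we can choose $c_*$ so that $I$ is $d_0$-short. Consider the particles that lie on $\gamma_0$ at time $t_0$, at heights in $[0,1]$. By Lemma 10 and continuity, their heights oscillate by at most $d_0$ on $I$. By Lemma 9, their positions oscillate by at most $3d_0$.

Let $\tilde p$ be the particle at height $1$ at time $t_0$. By Cauchy's formula, $\tilde p(t)=\Phi^t_\sigma(p_0(t))$ for a constant $\sigma>0$. The arc between $p_0$ and $\tilde p$ has length at most $2$, and $|\partial_s\omega|\le4\eta|\omega|$ along it. Therefore
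$$\big|\tilde p(t)-p_0(t)-\sigma\,\omega(p_0(t),t)\big|\le10\eta\,\sigma|\omega(p_0(t),t)| .$$
The chord $\tilde p-p_0$ has length at least $0.99$ and oscillates by at most $6d_0\le6\eta$. So the relative change of $\omega(p_0(t),t)$ on $I$ is at most $100\eta<10^{-4}$. ∎

## 4. Proofs of Theorems 3 and 1

### Proof of Theorem 3

We remove assumption 3 of Proposition 6 by induction on scales. By translation and scaling, take $x_0=0$ and $L=U=1$. Replacing $\Omega_*$ by $\max\{100,\Omega_*\}$ only affects the constant $c$. Put $\Lambda=\log\Omega_*$ and $\theta=1$. For dyadic $r\le\eta$, consider the following statement.

> $\mathsf S(r)$: every strong path on a subinterval of $J$ of length at most $c_*r^{5/2}/\Lambda$ that meets $B_{1-100r}$ is $(r/10,10^{-4})$-steady.

Since $u$ and $\nabla u$ are bounded on $\mathbb R^3\times J$, the statement holds for all sufficiently small $r$.

We show that $\mathsf S(r/2)$ implies $\mathsf S(r)$. Take a path as in $\mathsf S(r)$, defined on an interval $I$ and passing through a point $x_1\in B_{1-100r}$.

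Because $2^{5/2}<6$, any strong path on a subinterval of $I$ splits into six pieces short enough for $\mathsf S(r/2)$. Suppose such a path meets $B(x_1,10r)$. Apply $\mathsf S(r/2)$ to a piece that meets this ball, and then successively to the adjacent pieces. All of them stay in $B(x_1,11r)\subset B_{1-50r}$, and the whole path is $(r,10^{-3})$-steady.

Now rescale:
$$\tilde u(x,t)=r^{3/2}u(x_1+rx,\ r^{5/2}t).$$
This is an Euler solution. The scaling preserves energy and multiplies vorticity by $r^{5/2}$. On $B_{100}$, the new direction field is $r$-Lipschitz where $|\tilde\omega|\ge r^{5/2}$. Thus Proposition 6 applies with threshold $r^{5/2}$ and the same $\Omega_*$. It yields $\mathsf S(r)$.

So $\mathsf S(r_0)$ holds for the largest dyadic $r_0\le\eta$. Choose $c$ so that $|J|\le c_*r_0^{5/2}/\Lambda$. Since $|\omega(0,t_0)|\ge3$, the statement $\mathsf S(r_0)$ and continuity show that $p$ is a strong path on all of $J$. The conclusion follows. ∎

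### Proof of Theorem 1

Put $b(t)=\Omega(t)$ under (H), and $b(t)=|\omega(p(t),t)|$ under (H′). In both cases $b$ is positive and continuous, and $b\le\Omega\le b/c_0$.

**Claim.** Suppose that $s<t$, that $b(t)=\frac32b(s)$, and that $b\le b(t)$ on $[s,t]$. Suppose also that $f(t)\le2f(s)$ and $b(t)\ge48f(t)$. Then, for an absolute constant $c'>0$,
$$\int_s^tf\ \ge\ \frac{c'}{\log\big(b(t)/(c_0f(t))\big)}. \tag{15}$$

Under (H), let $p$ be a particle with $|\omega(p(t),t)|=\Omega(t)$. In both cases put $x_0=p(t)$. Let $[s',t]$ be the maximal subinterval of $[s,t]$ on which $|p-x_0|\le L(t)/2$ and $|\omega(p)|\ge b(t)/2$.

For $t'\in[s',t]$, the ball $B(p(t'),L(t'))$ is $U(t')$-coherent and contains $B(x_0,L(t)/2)$. Monotonicity and $f(t)\le2f(s)$ give $L(t')\le2L(t)$. Hence $B(x_0,L(t)/2)$ is $8U(t)$-coherent throughout $[s',t]$.

If (15) fails with $c'$ small enough, then $t-s$ satisfies the time restriction of Theorem 3 for this ball, with $\Omega_*=b(t)/c_0$. That theorem strictly improves both inequalities defining $s'$, so $s'=s$. It also gives $b(s)\ge0.99\,b(t)$, which is a contradiction. This proves the claim.

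Let $t_k$ be the first time at which $b=(3/2)^kb(0)$, when such a time exists. Put
$$y_k=\log\Big(c_0^{-1}\max\{48,\ b(t_k)/f(t_k)\}\Big)\ge1 .$$
Since $f$ is nondecreasing, $y_{k+1}\le y_k+1$.

If $y_{k+1}>y_k$, then $f(t_{k+1})\le2f(t_k)$ and $b(t_{k+1})\ge48f(t_{k+1})$. The claim then gives $\int_{t_k}^{t_{k+1}}f\ge c'/(2y_k)$. So in every case
$$\log y_{k+1}-\log y_k\le C\int_{t_k}^{t_{k+1}}f .$$
Summing, we get $y_k\le(\log R_0)\exp\big(C\int_0^{t_k}f\big)$.

Given $t$, take the largest $k$ with $t_k\le t$. Then $\Omega(t)\le\frac32b(t_k)/c_0\le\frac32f(t)e^{y_k}$, which proves (2). If $\int_0^Tf<\infty$, then $\Omega$ is bounded by a constant multiple of $f$, and [2] excludes blow-up. ∎

## 5. Proof of Theorem 4

**(a)** Put $n_0=\lceil C_0\rceil$, $\ell=L/(2n_0)$, $\ell_*=L_*/(2n_0)$ and $\lambda=c_0e^{-C_0}/2$.

For a particle $p$ and $\sigma>0$, let $r(t)=|\Phi_\sigma^t(p(t))-p(t)|$. Discard the pairs $(p,\sigma)$ with $r\equiv0$, and define
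$$g_{p,\sigma}(t)=\sigma^{-1}\,r\min(r,\ell_*)^\beta,\qquad\mathcal N(t)=\sup_{p,\sigma}g_{p,\sigma}(t).$$
Since $r\le\sigma\Omega$, we have $g_{p,\sigma}\le\Omega\min(r,\ell_*)^\beta$.

By (G), the given segment contains a subarc of length $2\ell$ and total curvature at most $1$. Its chord is at least $\ell$. Along it $|\omega|\ge2\lambda\Omega$, so it corresponds to some $\sigma\le\ell/(\lambda\Omega)$. Therefore
$$\lambda\Omega\ell^\beta\le\mathcal N\le\Omega\ell_*^\beta. \tag{16}$$

Fix $\vartheta\in(0,1)$. Whenever $g_{p,\sigma}\ge\vartheta\mathcal N$, these bounds force $r\ge(\vartheta\lambda)^{1/\beta}\ell$. By Cauchy's formula, $r$ is the distance between two particles, so $|\dot r|\le2\|u\|_\infty$. Thus, at almost every such time,
$$\frac d{dt}\log g_{p,\sigma}\le4(\vartheta\lambda)^{-1/\beta}\,\|u\|_\infty/\ell. \tag{17}$$

Since also $|\dot r|\le\|\nabla u\|_\infty r$, the functions $\log g_{p,\sigma}$ are uniformly Lipschitz on $[0,t]$. On any sufficiently short subinterval, a pair that nearly attains the supremum at the right endpoint therefore satisfies $g_{p,\sigma}\ge\vartheta\mathcal N$ throughout. Integrate (17), sum over such subintervals, and let $\vartheta\to1$. This gives
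$$\mathcal N(t)\le\mathcal N(0)\exp\Big(4\lambda^{-1/\beta}\int_0^t\frac{\|u\|_\infty}{\ell}\,dt'\Big).$$
With (16), this is the stated estimate. The case $\beta=1$ and [2] give the criterion.

**(b)** Parametrize the material line by the variable $\sigma$ in Cauchy's formula, so that $ds=|\omega|\,d\sigma$. Let the segment be $[\sigma_1(t),\sigma_2(t)]$. Let $w_1,w_2$ be the values of $|\omega|$ at its ends, with $w_2$ the maximum on the segment.

We use the harmonic mean $H=L/(\sigma_2-\sigma_1)$ of $|\omega|$ in place of $Q$. It satisfies $H\le Q\le w_2$ and $\Omega\le e^{C_0}H/c_0$. The first variation of length gives
$$\dot L=\mathcal A+w_2\dot\sigma_2-w_1\dot\sigma_1,\qquad\mathcal A=[u\cdot\xi]_{\sigma_1}^{\sigma_2}-\int\kappa\,u\cdot n\,ds\le2U_\xi+C_0U_n .$$
Eliminating $\dot\sigma_2$, we find
$$\frac{\dot H}H=\frac{\dot L}L\Big(1-\frac H{w_2}\Big)+\frac H{w_2L}\big(\mathcal A+(w_2-w_1)\dot\sigma_1\big).$$
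The first term is nonpositive. In the second, $w_2-w_1\le(e^{C_0}-1)w_1$ and $|w_1\dot\sigma_1|\le(C_l+1)U_\xi$. Integrating in time proves (b). ∎

## References

1. L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Finite-time singularity formation for the three-dimensional Euler equations*, arXiv:2611.26772.
2. J. T. Beale, T. Kato, A. Majda, *Remarks on the breakdown of smooth solutions for the 3-D Euler equations*, Comm. Math. Phys. 94 (1984).
3. D. Chae, *Incompressible Euler equations: the blow-up problem and related results*, arXiv:math/0703405.
4. P. Constantin, *Geometric statistics in turbulence*, SIAM Review 36 (1994); *Geometric and analytic studies in turbulence*, in Trends and Perspectives in Applied Mathematics, Springer (1994). The criterion is restated in [7, §2].
5. P. Constantin, C. Fefferman, *Direction of vorticity and the problem of global regularity for the Navier–Stokes equations*, Indiana Univ. Math. J. 42 (1993).
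6. P. Constantin, C. Fefferman, A. Majda, *Geometric constraints on potentially singular solutions for the 3-D Euler equations*, Comm. PDE 21 (1996).
7. P. Constantin, M. Ignatova, V. Vicol, *On putative self-similarity for incompressible 3D Euler*, arXiv:2602.17570.
8. D. Córdoba, C. Fefferman, *On the collapse of tubes carried by 3D incompressible flows*, Comm. Math. Phys. 222 (2001).
9. J. Deng, T. Y. Hou, X. Yu, *Geometric properties and nonblowup of 3D incompressible Euler flow*, Comm. PDE 30 (2005); *Improved geometric conditions for non-blowup of the 3D incompressible Euler equation*, Comm. PDE 31 (2006).
10. M. Donati, L. Godard-Cadillac, *Hölder regularity for collapses of point vortices*, arXiv:2111.14230.
11. T. Y. Hou, Z. Shi, *Dynamic growth estimates of maximum vorticity for 3D incompressible Euler equations and the SQG model*, arXiv:1011.5514.
12. D. Iftimie, T. Sideris, P. Gamblin, *On the evolution of compactly supported planar vorticity*, Comm. PDE 24 (1999).
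13. Z. Lei, X. Ren, G. Tian, *A geometric characterization of potential Navier–Stokes singularities*, arXiv:2501.08976.
14. A. Majda, *Remarks on weak solutions for vortex sheets with a distinguished sign*, Indiana Univ. Math. J. 42 (1993).
15. C. Marchioro, M. Pulvirenti, *Vortices and localization in Euler flows*, Comm. Math. Phys. 154 (1993).
16. OpenAI, *Finite time blowup for the Euler equation*, preprint (2026); see also F. Zheng, *Finite-time blowup of the Euler equation without forcing*, arXiv:2610.02509.
17. L. C. Young, *An inequality of the Hölder type, connected with Stieltjes integration*, Acta Math. 67 (1936).
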